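# Symmetrization for every inner function: composition theorems for the approximate γ₂ norm and approximate degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kretschmer used symmetrization to prove a nearly tight lower bound on the approximate degree of the AND-OR tree. The strongest known generalization, due to Pednekar and Podder, is that constant-error approximate degree composes for total functions. We construct a symmetrization that works for every inner function and for a general class of norms. It shows that $\log\tilde\gamma_2(f\circ G)=\Omega(\widetilde{\deg}(f)\log\tilde\gamma_2(G))$ for every $f$ on $m$ bits and every two-party gadget $G$ with $\log\tilde\gamma_2(G)\ge C\log\log m$. This hypothesis is optimal up to the constant $C$. We also prove that approximate degree composes for all partial functions, and we determine the approximate degree of a composition of total functions at every error $\varepsilon\le1/3$.

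## 1. Introduction

### Definitions

Boolean values are $\pm1$. Boolean functions are nonconstant, and may be partial unless we call them total. An *$\varepsilon$-approximant* of a Boolean function $g$ on a finite set $X$ is a map $p:X\to[-1,1]$ with $|p-g|\le\varepsilon$ wherever $g$ is defined. If $f$ has $m$ input bits, then $(f\circ g)(x_1,\dots,x_m)=f(g(x_1),\dots,g(x_m))$ wherever the right side is defined.

When $X$ is a cube, $\deg_\varepsilon(g)$ is the least degree of an $\varepsilon$-approximant, and $\widetilde{\deg}=\deg_{1/3}$. For partial functions this is the usual bounded approximate degree. The map $y\mapsto(3y-y^3)/2$ preserves $[-1,1]$ and reduces error $\varepsilon$ to at most $3\varepsilon^2/2$. Applying it twice gives
$$\deg_{\varepsilon^2}(g)\le9\deg_\varepsilon(g)\qquad(\varepsilon\le1/2).\tag{1}$$

The $\gamma_2$ norm of a matrix is its Schur multiplier norm (see [LSŠ]):
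$$\gamma_2(P)=\max\Big\{\Big|\sum_{x,y}\alpha_xT_{xy}\beta_yP_{xy}\Big|:\ \|\alpha\|_2,\ \|\beta\|_2,\ \|T\|_{\rm op}\le1\Big\}.\tag{2}$$
For a sign matrix $G$, $\tilde\gamma_2(G)$ is the least $\gamma_2$ norm of a $1/3$-approximant. All implied constants are absolute unless indicated by a subscript.

### Previous results

**Degree.** Kretschmer [K] proved $\widetilde{\deg}(\mathrm{AND}_m\circ\mathrm{OR}_n)=\Omega(\sqrt{mn}/\log m)$ by symmetrization. The tight bound $\Omega(\sqrt{mn})$ is due to Sherstov [S1] and Bun and Thaler [BT]. It was extended to arbitrary total inner functions in [BBGK] and to all read-once formulas in [ABKRT].

Pednekar and Podder [PP] recently proved $\widetilde{\deg}(f\circ g)=\Omega(\widetilde{\deg}(f)\widetilde{\deg}(g))$ for all total $f,g$. They also treat promise threshold functions as inner functions. The matching upper bound for total functions is Sherstov's [S2]. His construction does not stay bounded when the inner function is partial, an obstacle discussed in [BBGK].

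**Matrices.** Less is known for $\tilde\gamma_2$. For symmetric $f$ and total $G$, Ben-David, Bouland, Garg and Kothari [BBGK] proved
$$\log\tilde\gamma_2(f\circ G)\ge\widetilde{\deg}(f)^{1-o(1)}\log\tilde\gamma_2(G),$$
with a polylogarithmic loss for $f=\mathrm{OR}$. They build on Sherstov's theorem for parity [S3].

For arbitrary $f$, the lifting theorems of [S4, SZ, LZ] need a gadget that is strongly balanced or has small discrepancy. They measure the gadget by discrepancy-type quantities, which can be exponentially smaller than $\log\tilde\gamma_2(G)$.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $f$ be any Boolean function on $m$ bits, and let $G$ be any sign matrix with $\ln\tilde\gamma_2(G)\ge C\ln\ln(20m)$. Both may be partial. Then
$$\ln\tilde\gamma_2(f\circ G)=\Omega\big(\widetilde{\deg}(f)\,\ln\tilde\gamma_2(G)\big).$$
The bound is tight whenever $\ln\tilde\gamma_2(G)\ge C\ln(20m)$. It becomes false if the hypothesis is weakened to $\ln\tilde\gamma_2(G)\ge\ln\ln m-O(1)$.

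By [LS], the same lower bound holds for the quantum communication complexity of $f\circ G$ with shared entanglement.

**Theorem 2.** For all partial Boolean functions $f$ and $g$,
$$\widetilde{\deg}(f\circ g)=\Theta\big(\widetilde{\deg}(f)\,\widetilde{\deg}(g)\big).$$

**Theorem 3.** Let $f,g$ be total, let $0<\varepsilon\le1/3$, and put $\eta=\min\{1/3,\ \varepsilon^{1/\deg f}\}$. Then
$$\deg_\varepsilon(f\circ g)=\Theta\big(\deg_\varepsilon(f)\,\deg_\eta(g)\big).$$
In particular, $\deg_\varepsilon(\mathrm{AND}_m\circ\mathrm{OR}_n)=\Theta\big(\min\{mn,\sqrt{mn\log(1/\varepsilon)}\}\big)$.

The tool behind the upper bound in Theorem 2 also answers Problem 8 of [K] (Section 4).

**Method.** As in [S1, PP], we average an approximant over distributions on $g^{-1}(\pm1)$. As in [PP], we then truncate a Taylor expansion. The new step is the choice of distributions. Pednekar and Podder build theirs from the nested spaces of low-degree polynomials. Their argument appears adaptable to partial outer functions and to smaller errors, but $\gamma_2$ has no such nested spaces. We obtain the distributions from the minimax theorem in a complex interpolation space. Our proofs use no result of [PP].

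## 2. The symmetrization theorem

Call a norm on $\mathbb C^X$ *admissible* if, under pointwise operations,
$$\|1\|=1,\qquad\|uv\|\le\|u\|\,\|v\|,\qquad\|\bar u\|=\|u\|.$$
Multiplying $u$ by the indicator of a point shows that $\|u\|_\infty\le\|u\|$.

Write $\langle\nu,u\rangle=\sum_x\nu(x)u(x)$, and let $\|\cdot\|^*$ be the dual norm. Let $M(g)$ be the least norm of a $1/3$-approximant of $g$. For $P:X^m\to\mathbb C$, put
$$\|P\|_\vee=\max\{|\langle\nu_1\otimes\dots\otimes\nu_m,P\rangle|:\ \|\nu_j\|^*\le1\text{ for all }j\}.$$
Given probability distributions $\mu_+$ and $\mu_-$ on $X$, define
$$\mu_z=\tfrac{1+z}2\mu_++\tfrac{1-z}2\mu_-\qquad(z\in\mathbb C).$$

**Theorem 4.** There is an absolute constant $C_0$ with the following property. Fix an admissible norm and a Boolean function $g$ on $X$. Suppose that $\ln M(g)\ge2C_0\ln\ln(20m)$, and put $\tau=C_0/\ln M(g)$. Then there are distributions $\mu_\pm$ on $g^{-1}(\pm1)$ such that, for every $P:X^m\to[-1,1]$, the real multilinear polynomial
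$$Q(z_1,\dots,z_m)=\langle\mu_{z_1}\otimes\dots\otimes\mu_{z_m},P\rangle$$
satisfies $|Q(z)|\le\frac54\|P\|_\vee^{\tau}$ for all $z\in\mathbb C^m$ with $\max_j|z_j|\le2$.

### 2.1 Complex interpolation

Let $\mathcal F$ be the space of bounded continuous maps from the strip $0\le\operatorname{Re}s\le1$ to $\mathbb C^X$ that are holomorphic in the interior. Give it the norm
$$\|F\|_{\mathcal F}=\sup_{t\in\mathbb R}\max\{\|F(it)\|_\infty,\ \|F(1+it)\|\}.$$
By the three-lines theorem, $\|F(s)\|_\infty\le\|F\|_{\mathcal F}$ throughout the strip. The space $\mathcal F$ is a Banach algebra, and the reflection $F^\sharp(s)=\overline{F(\bar s)}$ preserves its norm.

For $0<\tau<1$, Calderón's interpolation norm is
$$\|u\|_\tau=\inf\{\|F\|_{\mathcal F}:F(\tau)=u\}.$$
We use the duality theorem for complex interpolation [BL, §4.5]. In finite dimension it states that the dual of this norm is
$$\|\nu\|_\tau^*=\inf_{H\in\mathcal F,\ H(\tau)=\nu}\ \sup_{t\in\mathbb R}\max\{\|H(it)\|_1,\ \|H(1+it)\|^*\}.\tag{3}$$

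We also need an elementary estimate on imaginary powers.

**Lemma 5.** Let $0<\delta<T$, and let $H\in\mathcal F$ satisfy $\|T-H\|_{\mathcal F}\le T-\delta$. Then the pointwise principal powers $H^{\pm i}$ belong to $\mathcal F$. Their values have modulus at most $e^{\pi/2}$, and
$$\|H^{\pm i}\|_{\mathcal F}\le1+2\ln(T/\delta).$$

*Proof.* Write $H=T(1-E)$, where $\|E\|_{\mathcal F}\le\rho:=1-\delta/T$. All values of $H$ have positive real part, which gives the pointwise bound. For $n\ge1$,
$$\left|\binom{\pm i}{n}\right|=\frac1n\prod_{k=1}^{n-1}\sqrt{1+k^{-2}}\le\frac1n\sqrt{\frac{\sinh\pi}{\pi}}<\frac2n.$$
So the series $H^{\pm i}=T^{\pm i}\sum_n\binom{\pm i}n(-E)^n$ converges in $\mathcal F$. Its norm is at most $1+2\sum_{n\ge1}\rho^n/n=1+2\ln(T/\delta)$. ∎

### 2.2 Finding the distributions

**Lemma 6.** There is an absolute constant $C_1$ such that the following holds for $0<\tau<1$ and $0<\delta\le1/20$. If
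$$\ln M(g)>C_1\big(1/\tau+\ln\ln(1/\delta)\big),$$
then there are distributions $\mu_\pm$ on $g^{-1}(\pm1)$ with $\|\mu_z\|_\tau^*\le1+4\delta$ for all $|z|\le2$.

*Proof.* We assume that no such distributions exist and construct an approximant of $g$ with small norm.

**Step 1: minimax.** Let $\omega_k=3i^k$ for $k=0,1,2,3$. The convex hull of these four points contains the disc $|z|\le2$, and $z\mapsto\|\mu_z\|_\tau^*$ is convex. So for each pair $\mu_\pm$, some $k$ has $\|\mu_{\omega_k}\|_\tau^*>1+4\delta$. Also $\|\mu_z\|_\tau^*\ge\langle\mu_z,1\rangle=1$ for every $z$. By compactness,
$$\min_{\mu_\pm}\ \max_{\|w_k\|_\tau\le1}\ \sum_{k=0}^3\operatorname{Re}\langle\mu_{\omega_k},w_k\rangle>4+4\delta.$$

The objective is real-bilinear and both domains are compact and convex. By the minimax theorem, one tuple $(w_k)$ works for all $\mu_\pm$. After shrinking it slightly, we can write $w_k=F_k(\tau)$ with $\|F_k\|_{\mathcal F}\le1$.

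Put $U_k=1-F_k$ and $u_k=U_k(\tau)$. Then $0\le\operatorname{Re}u_k\le2$ and $|\operatorname{Im}u_k|\le1$, and
$$\sum_k\operatorname{Re}\langle\mu_{\omega_k},u_k\rangle\le-4\delta\qquad\text{for all }\mu_\pm.\tag{4}$$

Define real functions on $X$ by
$$a=4\delta+\sum_k\operatorname{Re}u_k,\qquad b=\operatorname{Re}u_2-\operatorname{Re}u_0+\operatorname{Im}u_1-\operatorname{Im}u_3.$$
Then $a>0$, $|b|\le4$, and $\sum_k\operatorname{Re}(\omega_ku_k)=-3b$. For point masses at $x_\pm\in g^{-1}(\pm1)$, inequality (4) reads
$$(b+a/3)(x_-)\le(b-a/3)(x_+).$$
Choose $\lambda$ between the maximum of the left side and the minimum of the right side. Then $|\lambda|\le4$, and
$$g\cdot\frac{b-\lambda}{a}\ge\frac13\qquad\text{wherever }g\text{ is defined.}\tag{5}$$

**Step 2: removing the denominator.** The function $a$ may be as small as $4\delta$, so dividing by it directly is too costly. We use imaginary powers instead. Put $R_k=(U_k+U_k^\sharp)/2$, so that $R_k(\tau)=\operatorname{Re}u_k$. Define
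$$\begin{aligned}
A&=4\delta+R_0+R_1+R_2+R_3,\\
V&=8\delta+R_0+2R_1+3R_2+2R_3,\\
W&=4\delta-i\lambda+R_0+U_1+R_2+U_3^\sharp.
\end{aligned}$$

Let $T=8+8/\delta$. Each of $1-U_k$, $1-U_k^\sharp$ and $1-R_k$ has norm at most $1$. Hence
$$\|T-A\|_{\mathcal F}\le T-4\delta,\qquad\|T-V\|_{\mathcal F}\le T-8\delta.$$
With $c=T-4-4\delta\ge8/\delta$, we also have
$$\|T-W\|_{\mathcal F}\le|c+i\lambda|+4\le c+\frac{\lambda^2}{2c}+4\le T-3\delta.$$
Lemma 5 therefore applies to $A$, $V$, $W$ and $W^\sharp$. The product $\Phi=V^iA^{-i}W^i(W^\sharp)^{-i}\in\mathcal F$ satisfies
$$\|\Phi(it)\|_\infty\le e^{2\pi},\qquad\|\Phi(1+it)\|\le K:=\big(1+2\ln(T/\delta)\big)^4.\tag{6}$$

Define $r:X\to[-1,1]$ and $\theta:X\to(-\pi/2,\pi/2)$ by
$$r=\frac{\operatorname{Re}u_2-\operatorname{Re}u_0}{a},\qquad\tan\theta=\frac{\operatorname{Im}u_1-\operatorname{Im}u_3-\lambda}{a}.$$
Then $A(\tau)=a$, $V(\tau)=a(2+r)$ and $W(\tau)=a(1+i\tan\theta)$. Consequently
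$$\xi:=\Phi(\tau)=(2+r)^ie^{-2\theta}.$$

Inequality (5) says that $g\cdot(r+\tan\theta)\ge1/3$. So $\xi$ maps $g^{-1}(\pm1)$ into the compact set
$$L_\pm=\Big\{(2+r)^ie^{-2\theta}:\ |r|\le1,\ |\theta|\le\tfrac\pi2,\ \pm(r\cos\theta+\sin\theta)\ge\tfrac13\cos\theta\Big\}.$$
These two sets are disjoint. Indeed, the parametrization is injective because $0\le\ln(2+r)<2\pi$, and the two inequalities together would force $\cos\theta=\sin\theta=0$. The sets $L_\pm$ do not depend on any of the data.

**Step 3: the approximant.** Fix $\kappa\in(0,1)$ smaller than a third of the distance between $L_+$ and $L_-$. By the Weierstrass theorem, there is a real-valued polynomial $\Pi(\zeta,\bar\zeta)$ such that

- $|\Pi|\le1$ on the disc $|\zeta|\le e^\pi+1$, and
- $\pm\Pi\ge2/3$ at all points within distance $\kappa$ of $L_\pm$.

Both $\kappa$ and $\Pi$ are fixed once and for all.

Let $K'=K(e^{2\pi}/\kappa)^{1/\tau}$. For every $\nu\in\mathbb C^X$, (6) and the three-lines theorem give
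$$\begin{aligned}
|\langle\nu,\xi\rangle|&\le(e^{2\pi}\|\nu\|_1)^{1-\tau}(K\|\nu\|^*)^\tau\\
&\le(\kappa\|\nu\|_1)^{1-\tau}(K'\|\nu\|^*)^\tau\le\kappa\|\nu\|_1+K'\|\nu\|^*.
\end{aligned}$$
The last expression is the support function of the compact convex set $\{v+v':\|v\|_\infty\le\kappa,\ \|v'\|\le K'\}$. So $\xi$ lies in this set. That is, some $\xi'$ has $\|\xi-\xi'\|_\infty\le\kappa$ and $\|\xi'\|\le K'$.

Since $|\xi|\le e^\pi$ on all of $X$, the function $\Pi(\xi',\overline{\xi'})$ is a $1/3$-approximant of $g$. By admissibility, its norm is $O\big((K')^{\deg\Pi}\big)$. As $T/\delta\le16/\delta^2$, this gives
$$\ln M(g)\le O\big(1/\tau+\ln\ln(1/\delta)\big),$$
which is a contradiction if $C_1$ is large enough. ∎

*Proof of Theorem 4.* Take $C_0=2C_1$ and $\delta=1/(20m)$. Then $\tau<1/2$, and
$$C_1\big(1/\tau+\ln\ln(1/\delta)\big)\le\tfrac34\ln M(g).$$
Let $\mu_\pm$ be given by Lemma 6. Fix $z$ with all $|z_j|\le2$, and fix $c>1+4\delta$. By (3), there are $H_j\in\mathcal F$ with $H_j(\tau)=\mu_{z_j}$, $\|H_j(it)\|_1\le c$ and $\|H_j(1+it)\|^*\le c$.

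The function $s\mapsto\langle H_1(s)\otimes\dots\otimes H_m(s),P\rangle$ is bounded by $c^m$ on the left edge of the strip and by $c^m\|P\|_\vee$ on the right edge. The three-lines theorem gives $|Q(z)|\le c^m\|P\|_\vee^\tau$. Let $c$ decrease to $1+4\delta$, and note that $(1+4\delta)^m\le e^{1/5}<5/4$. ∎

## 3. The lower bounds in Theorems 1 and 2

**Corollary 7.** In the setting of Theorem 4, let $P$ be an $\varepsilon$-approximant of $f\circ g$, where $\varepsilon\le1/3$. Then

(a) $\deg_{\varepsilon+\beta}(f)\le\tau\log_2\|P\|_\vee+\log_2(1/\beta)+3$ for every $0<\beta\le1$;

(b) $\widetilde{\deg}(f)=O(\tau\ln\|P\|_\vee)$.

*Proof.* For $a\in\{\pm1\}^m$, the value $Q(a)$ is an average of $P$ over inputs with $g(x_j)=a_j$ for all $j$. So $Q$ is an $\varepsilon$-approximant of $f$. Put $B=\frac54\|P\|_\vee^\tau$.

We first bound $B$ from below. Choose $a,a'$ with $f(a)=1$ and $f(a')=-1$, and set $z(t)=\frac{a+a'}2+t\frac{a-a'}2$. Each coordinate of $z(t)$ is $\pm1$ or $\pm t$. The polynomial $\frac12\big(Q(z(t))-Q(z(-t))\big)$ vanishes at $0$, is bounded by $B$ on $|t|\le2$, and is at least $2/3$ at $t=1$. The Schwarz lemma gives $B\ge4/3$, that is,
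$$\tau\ln\|P\|_\vee\ge\ln(16/15).\tag{7}$$

For any $a\in\{\pm1\}^m$, apply Cauchy's estimate to $t\mapsto Q(ta)$. It shows that the homogeneous part of $Q$ of degree $l$ has modulus at most $B2^{-l}$ at $a$. So discarding all terms of degree above $\lceil\log_2(2B/\beta)\rceil$ changes $Q$ by at most $\beta/2$ on the cube. Dividing by $1+\beta/2$ restores the range $[-1,1]$ and adds at most $\beta/2$ to the error. This proves (a).

For (b), take $\beta=1/6$, apply (1), and use (7) to absorb the additive constant. ∎

**Lower bound in Theorem 1.** The Schur multiplier norm $\gamma_2$ is admissible on the set of matrix entries. By (2), its dual unit ball is the convex hull of the matrices $(\alpha_xT_{xy}\beta_y)$. A tensor product of such matrices has the same form, so $\|P\|_\vee\le\gamma_2(P)$. (This is the product property of [LSŠ].)

Take $C=2C_0$ and apply Corollary 7(b) to an optimal approximant of $f\circ G$. Since $\tau=C_0/\ln\tilde\gamma_2(G)$, the bound follows. ∎

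**Lower bound in Theorem 2.** Let $X=\{\pm1\}^n$ and $d=\widetilde{\deg}(g)$. For $L\ge0$, the norm
$$\|u\|=\sum_{S\subseteq[n]}|\hat u(S)|\,e^{L|S|}$$
is admissible, because $|S\triangle S'|\le|S|+|S'|$.

The $1/3$-approximants of $g$ form a compact set on which $\sum_{|S|\ge d}|\hat u(S)|$ is positive. Hence $M(g)\ge c_ge^{Ld}$, where $c_g>0$ does not depend on $L$. In particular, Theorem 4 applies for all large $L$.

Let $P$ be an $\varepsilon$-approximant of $f\circ g$ of degree $D$. Expanding $P$ in characters gives $\|P\|_\vee\le2^{mn}e^{LD}$. Therefore
$$\limsup_{L\to\infty}\ \tau\ln\|P\|_\vee\le C_0D/d.$$
Corollary 7(b) now gives $\widetilde{\deg}(f)=O(D/d)$. ∎

The same limit in Corollary 7(a) shows that, for all partial $f,g$, all $\varepsilon\le1/3$ and all $0<\beta\le1$,
$$\deg_{\varepsilon+\beta}(f)\le2C_0\,\frac{\deg_\varepsilon(f\circ g)}{\widetilde{\deg}(g)}+\log_2\frac1\beta+3.\tag{8}$$

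## 4. Robust polynomials that stay bounded

We need the classical Bernstein–Walsh–Siciak estimate for the cube, and include its proof.

**Lemma 8.** Let $p$ have degree at most $d\ge1$, with $|p|\le1$ on $[-1,1]^m$.

(a) If $|\operatorname{Im}\zeta_j|\le h$ for all $j$, then $|p(\sin\zeta_1,\dots,\sin\zeta_m)|\le e^{dh}$.

(b) If $|z_j|\le2$ for all $j$, then $|p(z)|\le5^d$.

(c) The map $\zeta\mapsto p(\sin\zeta_1,\dots,\sin\zeta_m)$ is $ed$-Lipschitz on $\mathbb R^m$ in the maximum norm.

*Proof.* For (a), assume $h>0$ and write $\zeta_j=\alpha_j+i\beta_j$. Set
$$y_j(\phi)=\sin\alpha_j\frac{\cosh\beta_j}{\cosh h}\cos\phi+\cos\alpha_j\frac{\sinh\beta_j}{\sinh h}\sin\phi.$$
Then $y_j(\phi)\in[-1,1]$ for real $\phi$, and $y_j(ih)=\sin\zeta_j$. So $p(y(\phi))$ is a trigonometric polynomial of degree at most $d$, bounded by $1$ on $\mathbb R$. By the maximum principle, its modulus at $ih$ is at most $e^{dh}$.

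For (b), write $z_j=\sin\zeta_j$. Then $|\sinh\operatorname{Im}\zeta_j|\le2$, so (a) applies with $e^h=2+\sqrt5<5$. Part (c) follows from (a) and Cauchy's estimate on discs of radius $1/d$. ∎

Fix a smooth function $\sigma:[-1,1]\to\mathbb R$ with $\sigma(y)=\pm\pi/2$ whenever $\pm y\ge1/3$. Put $s(y)=\sin\sigma(y)$, so that $s(y)=\operatorname{sgn}y$ for $|y|\ge1/3$.

**Theorem 9.** Let $p$ be a real polynomial of degree $d\ge1$ with $|p|\le1$ on $[-1,1]^m$, and let $0<\kappa<1$. There is a real polynomial $\tilde p$ of degree $O_\kappa(d)$ such that, for every $y\in[-1,1]^m$,
$$|\tilde p(y)|\le1\qquad\text{and}\qquad|\tilde p(y)-p(s(y_1),\dots,s(y_m))|\le\kappa.$$

*Proof.* Expand $\sigma=\sum_{k\ge0}c_kT_k$ in Chebyshev polynomials. Since $\sigma$ is smooth, $B=\sum_kk^2|c_k|$ is finite. For $v\in[-1,1]$ and complex $|t|\le1$, put
$$\chi(v,t)=\sum_{k\ge0}c_kT_k(v)\,(2t^k-t^{2k}).$$
Since $1-(2t^k-t^{2k})=(1-t^k)^2$, we have
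$$|\chi(v,t)-\sigma(v)|\le B|1-t|^2\le2B\operatorname{Re}(1-t).\tag{9}$$

Define
$$\Psi(y,t)=e^{-2Bd(1-t)}\,p\big(\sin\chi(y_1,t),\dots,\sin\chi(y_m,t)\big)=\sum_{l\ge0}\Psi_l(y)\,t^l.$$
As a function of $t$, this is continuous on the closed unit disc and holomorphic inside. By (9) and Lemma 8(a), $|\Psi|\le1$.

The coefficient of $t^l$ in $\chi(v,t)$ is a real polynomial in $v$ of degree at most $l$. This property is preserved under sums, products, and substitution into entire functions with real coefficients. So $\Psi_l$ is a real polynomial of degree at most $l$.

Now take $\omega=\kappa/(10B+2)$ and $t=1-\omega/d$. By (9) and Lemma 8(c),
$$|\Psi(y,t)-p(s(y_1),\dots,s(y_m))|\le2B\omega+eB\omega^2/d\le5B\omega.$$

We truncate the series by a classical device of Babenko. Let $K=\lceil(d/\omega)\ln(1/\omega)\rceil$ and
$$q(y)=\sum_{l<K}\Psi_l(y)\,t^l\big(1-t^{2(K-l)}\big).$$
Then
$$\Psi(y,t)-q(y)=t^K\sum_{l\ge0}\Psi_l(y)\,t^{|l-K|}.$$
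The last sum is the average of $e^{-iK\phi}\Psi(y,e^{i\phi})$ against the Poisson kernel $\sum_{n\in\mathbb Z}t^{|n|}e^{in\phi}$. Its modulus is therefore at most $1$.

Since $t^K\le\omega$, the polynomial $q$ is within $(5B+1)\omega=\kappa/2$ of the target. Take $\tilde p=q/(1+\kappa/2)$. ∎

**Upper bounds in Theorems 1 and 2.** Let $p$ be a multilinear $1/9$-approximant of $f$ of degree $O(\widetilde{\deg}f)$. By multilinearity, $|p|\le1$ on $[-1,1]^m$. Theorem 9 with $\kappa=1/9$ gives $\tilde p$ of degree $k=O(\widetilde{\deg}f)$. If $q$ is a $1/3$-approximant of the inner function, then $\tilde p(q(x_1),\dots,q(x_m))$ is a $2/9$-approximant of the composition. This completes the proof of Theorem 2.

For matrices, $\tilde p$ has at most $(m+1)^k$ monomials. Its coefficients have modulus at most $5^k$, by Lemma 8(b) and Cauchy's estimate. Since $\gamma_2$ is submultiplicative and unchanged by repeating rows or columns,
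$$\tilde\gamma_2(f\circ G)\le\big(5(m+1)\max\{1,\tilde\gamma_2(G)\}\big)^k.$$
This proves the tightness claim in Theorem 1. ∎

**Kretschmer's problem.** Problem 8 of [K] asks for a polynomial of degree $O(\sqrt m)$ on $[0,1]^m$ with two properties. It must lie in $[0,1/3]$ whenever some $x_j\le1/3$, and in $[2/3,1]$ whenever all $x_j\ge2/3$.

Let $p$ be a multilinear $1/6$-approximant, of degree $O(\sqrt m)$, of the function that equals $1$ only at $(1,\dots,1)$ [NS]. Take $\kappa=1/6$ in Theorem 9. Then
$$\tfrac12\big(1+\tilde p(2x_1-1,\dots,2x_m-1)\big)$$
has both properties. The second is immediate. For the first, multilinearity gives $p\le-5/6$ on every face of $[-1,1]^m$ on which some coordinate equals $-1$.

## 5. Proof of Theorem 3

In this section $f$ and $g$ are total. Put
$$N=\deg f,\qquad k=\log_2(1/\varepsilon),\qquad t=\min\{N,k\},\qquad D=\deg_\varepsilon(f\circ g).$$
The next lemma is a standard tensor-product argument with dual witnesses (compare [S3]).

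**Lemma 10.** Let $r$ be an integer with $1\le r\le N$, let $0<\rho<1$, and suppose $\varepsilon\le(\rho/4)^r$. Then $D\ge r\deg_\rho(g)$.

*Proof.* Choose $r$ variables from a top-degree monomial of $f$. The coefficient of their product is a nonzero multilinear polynomial in the remaining variables. So some restriction $h$ of $f$ to these $r$ variables has $\hat h([r])\ne0$. As $h$ is Boolean, $|\hat h([r])|\ge2^{-r}$.

Let $d=\deg_\rho(g)\ge1$. No polynomial of degree below $d$ is uniformly within $\rho/2$ of $g$, since rescaling it would give a $\rho$-approximant. By linear programming duality, there is a function $\psi$ that is orthogonal to all such polynomials and has $\|\psi\|_1=1$ and $\langle\psi,g\rangle>\rho/2$.

The tensor power $\psi^{\otimes r}$ has $\ell_1$ norm $1$ and is orthogonal to all polynomials of degree below $rd$. Since $\langle\psi,1\rangle=0$,
$$|\langle\psi^{\otimes r},h\circ g\rangle|=|\hat h([r])|\,\langle\psi,g\rangle^r>(\rho/4)^r\ge\varepsilon.$$
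Hence $\deg_\varepsilon(h\circ g)\ge rd$, and $h\circ g$ is a restriction of $f\circ g$. ∎

We always have $D\ge\widetilde{\deg}(g)$, because $g$ or $-g$ is a restriction of $f\circ g$. When $k\ge4$, we can also apply Lemma 10 with $\rho=1/3$ and $r=\min\{N,\lfloor k/4\rfloor\}$. Together these give
$$D\ge\frac t8\,\widetilde{\deg}(g),\qquad\deg_\varepsilon(f)\ge\frac t8.\tag{10}$$
The second inequality is the first with $g$ a single variable.

**Lower bound when $k\le4N$.** Here $\eta\ge1/16$, so $\deg_\eta(g)=O(\widetilde{\deg}g)$ by (1). Also $k\le4t=O(D/\widetilde{\deg}g)$ by (10). Apply (1), and then (8) with $\beta=\varepsilon/2$:
$$\deg_\varepsilon(f)\le9\deg_{3\varepsilon/2}(f)=O\big(D/\widetilde{\deg}(g)+k\big)=O\big(D/\deg_\eta(g)\big).$$

**Lower bound when $k>4N$.** Here $\eta=\varepsilon^{1/N}<1/16$. Lemma 10 with $r=N$ and $\rho=4\eta$ gives $D\ge N\deg_{4\eta}(g)$. Since $(4\eta)^2\le\eta$ and $N\ge\deg_\varepsilon(f)$, inequality (1) yields $D\ge\deg_\varepsilon(f)\deg_\eta(g)/9$.

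**Upper bound.** We use the series for the sign function from Sherstov [S2]. Let $p$ be a multilinear $\varepsilon^2$-approximant of $f$ of degree $d\le9\deg_\varepsilon(f)$. Let $q$ be an $\eta^4$-approximant of $g$ of degree at most $81\deg_\eta(g)$. Write $y_j=q(x_j)$, so that $0\le1-y_j^2\le2\eta^4$. Define
$$\Psi(w)=p\left(\frac{y_1}{\sqrt{1-w(1-y_1^2)}},\dots,\frac{y_m}{\sqrt{1-w(1-y_m^2)}}\right).$$
Then $\Psi(1)=p(g(x_1),\dots,g(x_m))$.

On the disc $|w|\le1/\eta$, the arguments of $p$ are holomorphic and have modulus at most $2$. So $|\Psi|\le5^d$ there, by Lemma 8(b). The coefficient of $w^l$ is a polynomial of degree at most $d+2l$ in the $y_j$, and its modulus is at most $5^d\eta^l$.

Sum these coefficients over $l\le K:=2d+2\lceil t\rceil$. Since $\eta\le1/3$ and $\eta^t\le\varepsilon$, the omitted tail is at most $5^d\eta^K/2\le\varepsilon^2/2$. Dividing the sum by $1+\varepsilon^2/2$ gives an approximant of $f\circ g$ with error at most $2\varepsilon^2\le\varepsilon$. By (10), its degree is at most
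$$(d+2K)\deg q=O\big(\deg_\varepsilon(f)\deg_\eta(g)\big).$$

**The AND-OR tree.** It is known that $\deg_\varepsilon(\mathrm{OR}_n)=\Theta(\min\{n,\sqrt{n\log(1/\varepsilon)}\})$, and likewise for AND [BCWZ, dW]. So the formula just proved gives $\Theta(\sqrt{mk}\cdot\sqrt n)$ when $k\le m$. It gives $\Theta(m\cdot\min\{n,\sqrt{nk/m}\})$ when $k>m$. Both agree with the statement. ∎

## 6. The hypothesis of Theorem 1 is optimal

**Proposition 11.** For infinitely many $m$, there are a partial function $f$ on $m$ bits and a total sign matrix $G$ such that
$$\tilde\gamma_2(G)=\Omega(\log m),\qquad\widetilde{\deg}(f)=\Omega(m^{1/6}/\log m),\qquad\ln\tilde\gamma_2(f\circ G)=O(\log^2m).$$

*Proof.* Let $N$ be large and $m=N^6$.

**The gadget.** Let $G(x,y)=\operatorname{sgn}(x-y)$ for even $x\in[2N]$ and odd $y\in[2N]$. We use the standard Hilbert-matrix witness. The matrix $(1/(x-y))$ has operator norm at most $\pi/2$, because it is a submatrix of the convolution operator with symbol $\sum_{k\text{ odd}}e^{ik\phi}/k=\pm i\pi/2$. Taking uniform $\alpha,\beta$ in (2) gives
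$$\tilde\gamma_2(G)\ge\frac4{3\pi N}\sum_{x,y}\frac1{|x-y|}=\Omega(\log N).$$

**The outer function.** By Hoeffding's inequality and a union bound, there is a set $\mathcal C\subseteq\{\pm1\}^m$ of size $2^N$ with $|\langle a,a'\rangle|\le m/(32N^2)$ for all distinct $a,a'\in\mathcal C$.

Let $d=\lfloor(N-1)/\log_2(m+1)\rfloor$. The polynomials of degree at most $d$ form a space of dimension at most $(m+1)^d<|\mathcal C|$. So some nonzero $\psi:\mathcal C\to\mathbb R$ is orthogonal to all of them. Let $f=\operatorname{sgn}\psi$ on $\mathcal C$, with $\operatorname{sgn}0=1$. Every $1/3$-approximant of $f$ has positive inner product with $\psi$. Hence $\widetilde{\deg}(f)>d$.

**A protocol for $f\circ G$.** Alice holds $x$ and Bob holds $y$, both in $[2N]^m$. They are promised that $a^*=(G(x_j,y_j))_j$ lies in $\mathcal C$. Since $\langle a^*,x-y\rangle\ge m$, the string $a^*$ belongs to at least one of the lists
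$$\{a\in\mathcal C:\langle a,x\rangle\ge m/2\},\qquad\{a\in\mathcal C:\langle a,-y\rangle\ge m/2\}.$$
Alice knows the first list and Bob knows the second. If a list has $\Lambda$ elements, then applying Cauchy–Schwarz to their sum gives
$$\Lambda m/2\le2Nm\sqrt{\Lambda+\Lambda^2/(32N^2)}.$$
Hence $\Lambda\le32N^2$.

The players use public coins to sample $O(\log N)$ coordinates, and exchange their inputs at those coordinates. They discard every list element that disagrees with $a^*$ on the sample. Distinct elements of $\mathcal C$ differ in at least $m/3$ places, so with probability at least $5/6$ only $a^*$ survives. The players output the value of $f$ on a survivor, or $1$ if there is none. This takes $c=O(\log^2N)$ bits.

The expected output is a $1/3$-approximant of $f\circ G$. It is an average of signed sums of at most $2^c$ rectangles, so its $\gamma_2$ norm is at most $2^c$. ∎

This completes the proof of Theorem 1. The example uses a partial outer function. We do not know whether, for total $f$, it suffices that $\tilde\gamma_2(G)$ exceed an absolute constant.
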